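\documentclass[11pt,letterpaper]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\inte}{int}
\newcommand{\RR}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\sff}{\mathrm{I\!I}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Volume growth of Hilbert geometries with arbitrary boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the asymptotic formula of Berck, Bernig and Vernicos for the volume of large balls in a Hilbert geometry holds for every convex body in every dimension. The formula was known in the plane and for bodies of class $C^{1,1}$. We deduce that an $n$-dimensional Hilbert geometry which is uniformly far from hyperbolic space at each of its points has volume entropy bounded away from $n-1$. No group action is assumed.
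\end{abstract}

\section{Introduction}

For a convex body $K\subseteq\RR^n$, $n\ge2$, the \emph{Hilbert distance} between distinct interior points $x,z$ is
\[
d_K(x,z)=\frac12\log\frac{|p-x|\,|q-z|}{|p-z|\,|q-x|},
\]
where $p,q\in\partial K$ and the points $q,x,z,p$ lie on a line in this order. This is a projectively invariant Finsler metric for which line segments are geodesics. When $K$ is an ellipsoid, it is the Klein model of hyperbolic space. We write $\Vol$ and $\Area$ for the associated measures of dimensions $n$ and $n-1$. These may be the Busemann measures, the Holmes--Thompson measures, or any others allowed in Section \ref{basicsec}.

\medskip
Suppose that $0\in\inte K$, and let $B_R$ and $S_R$ be the closed Hilbert ball and the Hilbert sphere of radius $R$ about $0$. The \emph{volume entropy} of $K$ is
\[
\Ent(K):=\limsup_{R\to\infty}\frac1R\log\Vol(B_R).
\]
Colbois and Verovic \cite{CV} showed that $\Ent(K)=n-1$ when $\partial K$ is smooth and positively curved. The conjectured bound $\Ent(K)\le n-1$ for all convex bodies was proved by Tholozan \cite{Th}, and by a different method by Vernicos and Walsh \cite{VW}.

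\medskip
Berck, Bernig and Vernicos \cite{BBV} found the coefficient of $e^{(n-1)R}$ in $\Vol(B_R)$ in two cases: when $n=2$, and when $\partial K$ is of class $C^{1,1}$. It is a multiple of the following invariant, which they introduced.

\begin{definition}[Centro-projective area]\normalfont
For $p\in\partial K$, let $a(p)>0$ be determined by $-a(p)p\in\partial K$. The \emph{centro-projective area} of $K$ with respect to $0$ is
\[
\cA(K):=\int_{\partial K}\left(\frac{2a}{1+a}\right)^{\frac{n-1}2}\frac{\sqrt\kappa}{\langle p,\nu\rangle^{\frac{n-1}2}}\,d\cH^{n-1}(p),
\]
where $\nu$ is the outer unit normal and $\kappa$ is the generalized Gauss curvature.
\end{definition}

This integral makes sense for every convex body, but the asymptotic formula was left open for general bodies of dimension $n\ge3$. The bounds in \cite{Th,VW} control the rate of growth and do not identify the coefficient. To our knowledge, neither the existence of the coefficient nor its vanishing when $\kappa=0$ almost everywhere has been established. Our main result settles the problem. It also treats the Holmes--Thompson volume of balls in the Funk metric, studied by Faifman \cite{Fa}.

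We write $\omega_n$ for the volume of the Euclidean unit ball, $|\cdot|$ for Lebesgue measure, and
\[
K^x:=(K-x)^\circ
\]
for the polar body of $K$ with respect to $x\in\inte K$.

\begin{Theorem}\label{mainthm}
Let $K\subseteq\RR^n$ be a convex body with $0\in\inte K$. Then
\begin{equation}\label{maineq}
\lim_{R\to\infty}\frac{\Vol(B_R)}{\sinh^{n-1}R}=\frac{\cA(K)}{n-1}
\qquad\text{and}\qquad
\lim_{R\to\infty}\frac{\Area(S_R)}{\sinh^{n-1}R}=\cA(K).
\end{equation}
Moreover,
\begin{equation}\label{funkeq}
\lim_{\eps\searrow0}\,\frac{\eps^{\frac{n-1}2}}{\omega_n}\int_{(1-\eps)K}|K^x|\,dx
=\frac{2^{-\frac{n-1}2}}{n-1}\int_{\partial K}\frac{\sqrt\kappa}{\langle p,\nu\rangle^{\frac{n-1}2}}\,d\cH^{n-1}(p).
\end{equation}
\end{Theorem}

Thus $\Vol(B_R)$ has order $e^{(n-1)R}$ if the affine surface area of $K$ is positive, and is $o(e^{(n-1)R})$ otherwise. Vernicos and Yang \cite{VY} proved that $\cA(K)\le n\omega_n$, with equality exactly for ellipsoids. Combining their inequality with \eqref{maineq} gives a comparison theorem for all Hilbert geometries: the ratio of $\Vol(B_R)$ to the volume of a hyperbolic ball of radius $R$ converges to a number in $[0,1]$, which equals $1$ only for ellipsoids.

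\medskip
The absence of regularity assumptions matters for our second result, where Theorem \ref{mainthm} is applied to limits of projective images of $K$. These limits may be irregular even when $K$ is smooth.

\begin{definition}[Distortion]\normalfont
For a convex body $L$, let $\beta(L)$ be the least $\lambda\ge1$ such that $c+E\subseteq L\subseteq c+\lambda E$ for some point $c$ and some ellipsoid $E$ centered at the origin. The \emph{distortion} of $K$ at $x\in\inte K$ is $\beta_K(x):=\beta(K^x)$.
\end{definition}

The distortion is a projective invariant of the pair $(K,x)$, and it equals $1$ only if $K$ is an ellipsoid. Its reciprocal is the projective squeezing function of Nikolov and Thomas \cite{NT}. We call a set \emph{separated} if its points are at mutual Hilbert distance at least $1$.

\begin{Theorem}\label{gapthm}
For every $n\ge2$ and $\lambda>1$ there exist $\delta,C>0$ with the following property. Let $K\subseteq\RR^n$ be a convex body, and let $Z\subseteq\inte K$ be a convex set on which $\beta_K\ge\lambda$. Then for every $o\in Z$ and $R\ge0$, a separated subset of $\{z\in Z: d_K(o,z)\le R\}$ has at most $Ce^{(n-1-\delta)R}$ points.
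\end{Theorem}

\begin{corollary}\label{cor}
Let $K\subseteq\RR^n$ be a convex body.
\begin{enumerate}
\item[(i)] If $\beta_K\ge\lambda>1$ on $\inte K$, then $\Ent(K)\le n-1-\delta(n,\lambda)$. In particular, if $\Ent(K)=n-1$, then some sequence of projective images of $K$ converges to a Euclidean ball.
\item[(ii)] Let $\Gamma$ be a discrete group of projective automorphisms of $\inte K$ which acts cocompactly on a nonempty convex set $Z\subseteq\inte K$. If $K$ is not an ellipsoid, then for $o\in Z$,
\[
\limsup_{R\to\infty}\frac1R\log\#\{\gamma\in\Gamma:d_K(o,\gamma o)\le R\}<n-1.
\]
\end{enumerate}
\end{corollary}

The earlier rigidity theorems that we know of all require a group. Crampon \cite{Cr} treated closed strictly convex manifolds, Barthelm\'e, Marquis and Zimmer \cite{BMZ} treated quotients of finite volume, and Zimmer \cite{Zi} treated projective Anosov representations. Part (i) needs no group, and part (ii) needs neither strict convexity nor Gromov hyperbolicity. We do not recover the noncompact case of \cite{BMZ}. Our constant $\delta$ comes from a compactness argument, and we do not know its optimal value.

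\medskip
The plan of the proof of Theorem \ref{mainthm} is borrowed from the work of Assouline, Sch\"utt and Werner \cite{ASW} on Riemannian illumination bodies. They attach a volume to each point at distance $t$ from the boundary, and evaluate it by comparing the boundary with a paraboloid in a window of width $\sqrt t$ and height $t$. A uniform estimate then lets them integrate along rays transversal to the boundary. This plan goes back to \cite{SW,Wer}, and the planar result of \cite{BBV} is also based on it. We apply it to the volume of $K^x$. The pointwise limit in Step I is essentially known \cite{MW,BBV}, and we prove it in the form that we need.

\medskip
The difficulty lies in the uniform estimate. In \cite{ASW,SW,Wer} the majorant is $\rho^{-\frac{n-1}{n+1}}$, where $\rho(p)$ is the radius of the largest ball in $K$ touching $\partial K$ at $p$. For our problem the same argument gives $\rho^{-\frac{n-1}2}$. When $n\ge3$, this function is not integrable even for a cube. In Step II we show instead that the integrands are bounded in $L^2(\partial K)$, by computing the volume of the image of $\nabla\log|K^x|$. Gradient maps of logarithmic Laplace transforms were used in this way by Klartag \cite{Kl} for the slicing problem. A discrete estimate of the same kind, which counts Macbeath regions of a given volume by passing to the polar body, is due to Arya, Arya, da Fonseca and Mount \cite{AAFM}; see also \cite{AM} for polarity in Hilbert geometry. Step III completes the proof with Vitali's convergence theorem.

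\medskip
Section \ref{convsec} fixes notation and derives integral formulas for $\Vol(B_R)$ and $\Area(S_R)$. Theorem \ref{mainthm} is proved in Section \ref{proofsec}, and Theorem \ref{gapthm} and its corollary in Section \ref{gapsec}. The Appendix contains elementary estimates on Hilbert balls of fixed radius.

\section{The Hilbert geometry of a convex body}\label{convsec}

\subsection{Basic definitions and facts}\label{basicsec}

Let $\BB$ be the Euclidean unit ball. We denote the support function of a convex set $L$ by $h_L$, and its gauge by $g_L$ when $0\in\inte L$. Thus $g_L=h_{L^\circ}$. Our reference for convex geometry is \cite{Sc}. In terms of gauges,
\begin{equation}\label{disteq}
d_K(x,z)=\frac12\log\frac{1+g_{K-x}(x-z)}{1-g_{K-x}(z-x)}.
\end{equation}
Expanding to first order in $z-x$, we see that the Finsler norm at $x$ is the support function of
\[
D_x:=\tfrac12\left(K^x-K^x\right).
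\]

A \emph{definition of volume} \cite{AT} assigns a multiple of Lebesgue measure to each finite-dimensional normed space, subject to two rules. Euclidean spaces receive their usual measure, and a linear map of norm at most $1$ between spaces of equal dimension does not increase measure. We fix such a definition. Applied to the Finsler norms and to their restrictions to hyperplanes, it gives the projectively invariant measures $\Vol$ and $\Area$.

\medskip
The function $\beta$ is affinely invariant and continuous on convex bodies in the Hausdorff metric. By John's theorem, $1\le\beta\le n$. The next lemma is a form of Benz\'ecri's compactness theorem \cite{Be}. Projective maps are always assumed to send no point of $K$ to infinity.

\begin{lemma}\label{projlemma}
If $T$ is a projective map and $x\in\inte K$, then $\beta_{TK}(Tx)=\beta_K(x)$. One can choose $T$ so that
\[
Tx=0\qquad\text{and}\qquad\beta_K(x)^{-1}\BB\subseteq TK\subseteq\BB.
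\]
If $\beta_K(x)=1$, then $K$ is an ellipsoid.
\end{lemma}

\begin{proof}
After translations we may assume that $x=Tx=0$. The projective maps in question are then
\[
Tz=\frac{Az}{1-\langle c,z\rangle},\qquad A\in\mathrm{GL}_n(\RR),\quad c\in\inte K^\circ.
\]
The inequality $\langle y,Tz\rangle\le1$ is equivalent to $\langle A^{\mathsf T}y+c,z\rangle\le1$. Hence
\[
(TK)^\circ=(A^{\mathsf T})^{-1}(K^\circ-c),
\]
which proves the invariance. If $c+E\subseteq K^\circ\subseteq c+\lambda E$, choose $A$ with $A^{\mathsf T}\BB=E$. Then $\BB\subseteq(TK)^\circ\subseteq\lambda\BB$, and the second assertion follows by polarity. When $\lambda=1$, the body $K$ is a bounded projective image of $\BB$, hence an ellipsoid.
\end{proof}

We call $K$ \emph{normalized} if $n^{-1}\BB\subseteq K\subseteq\BB$. By Lemma \ref{projlemma}, every pair $(K,x)$ is projectively equivalent to a pair $(K',0)$ with $K'$ normalized.

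\medskip
Let $\sigma(x)$ be the density of $\Vol$ with respect to Lebesgue measure. For $\xi\in\partial D_x$, let $\alpha(x,\xi)$ be the density, with respect to $\cH^{n-1}$, of the measure that the Finsler norm at $x$ induces on $\xi^\perp$. We compare both densities with
\[
w(x):=\frac{|K^x|}{\omega_n}.
\]

\begin{lemma}\label{densitylemma}
The ratios $\sigma(x)/w(x)$ and $|\xi|\,\alpha(x,\xi)/w(x)$ lie between $\beta_K(x)^{-n}$ and $\beta_K(x)^n$.
\end{lemma}

\begin{proof}
Let $\lambda=\beta_K(x)$ and $c+E\subseteq K^x\subseteq c+\lambda E$. Then $E\subseteq D_x\subseteq\lambda E$. The point $\xi_0\in\partial E$ on the ray through $\xi$ satisfies $|\xi_0|\le|\xi|\le\lambda|\xi_0|$. The Euclidean norm $h_E$ has volume density $|E|/\omega_n$. Since $\xi_0$ has dual norm $1$, the area density of $h_E$ on $\xi^\perp$ is $|E|/(\omega_n|\xi_0|)$. By monotonicity, each of $\sigma(x)$, $|\xi|\alpha(x,\xi)$ and $w(x)$ lies between $|E|/\omega_n$ and $\lambda^n|E|/\omega_n$.
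\end{proof}

\subsection{Normal points and Gauss curvature}

A point $p\in\partial K$ is \emph{normal} if $K$ has a unique outer unit normal $\nu$ at $p$ and coincides near $p$ with the set
\[
\{p+v-t\nu:\ v\in\nu^\perp,\ t\ge\varphi(v)\},
\]
where $\varphi$ is convex and
\begin{equation}\label{alexeq}
\varphi(v)=\tfrac12\sff(v)+o(|v|^2)\qquad\text{as }v\to0
\end{equation}
for a positive semidefinite quadratic form $\sff$ on $\nu^\perp$. We write $\kappa_1,\dots,\kappa_{n-1}$ for the eigenvalues of $\sff$, and $\kappa(p)$ for their product. By Alexandrov's theorem, $\cH^{n-1}$-almost every boundary point is normal.

\subsection{Integration over balls and spheres}

Assume that $0\in\inte K$, and define a finite measure on $\partial K$ by
\[
d\mu:=\langle p,\nu\rangle\,d\cH^{n-1}(p).
\]
It has the same null sets as $\cH^{n-1}$. For every Borel function $f\ge0$,
\begin{equation}\label{polareq}
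\int_Kf\,dx=\int_{\partial K}\int_0^1f(sp)\,s^{n-1}\,ds\,d\mu(p).
\end{equation}
Set $b(p):=g_K(-p)=1/a(p)$. By \eqref{disteq}, the segment $[0,p]$ meets $S_R$ at the point
\begin{equation}\label{epsReq}
x_R(p):=(1-\eps_R(p))\,p,\qquad\text{where}\qquad\eps_R:=\frac{1+b}{e^{2R}+b}.
\end{equation}
Define
\begin{equation}\label{Jeq}
J_R:=w(x_R)\,(1-\eps_R)^{n-1}\,|\partial_R\eps_R|,\qquad\text{where}\qquad|\partial_R\eps_R|=2\eps_R\,\frac{e^{2R}}{e^{2R}+b}.
\end{equation}

\begin{proposition}\label{integralprop}
There are measurable functions $\chi_R,\chi_R'$ on $\partial K$, with values between $\beta_K(x_R)^{-n}$ and $\beta_K(x_R)^n$, such that for every $R>0$ and every Borel set $Y\subseteq\inte K$,
\[
\Vol(B_R\cap Y)=\int_0^R\int_{\partial K}\mathbf 1_Y(x_r)\,\chi_rJ_r\,d\mu\,dr
\qquad\text{and}\qquad
\Area(S_R)=\int_{\partial K}\chi_R'J_R\,d\mu.
\]
\end{proposition}

\begin{proof}
For the first formula, substitute $s=1-\eps_r(p)$ in \eqref{polareq} and take $\chi_r=\sigma(x_r)/w(x_r)$. The bounds on $\chi_r$ are given by Lemma \ref{densitylemma}.

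\medskip
For the second, note that
\[
B_R=\{x:e^{2R}g_K(x)+g_K(-x)\le e^{2R}-1\}
\]
is a convex body with boundary $S_R$. For $\mu$-almost every $p$, the gauge $g_K$ is differentiable at $p$ and at $-p$. By \eqref{disteq}, the function $u:=d_K(0,\cdot)$ is then differentiable at $x=x_R(p)$. Let $\xi:=\nabla u(x)$. Since $u$ is $1$-Lipschitz for the Hilbert metric and increases at unit speed along $[0,p)$, we have $\langle\xi,\cdot\rangle\le h_{D_x}$, with equality at $p$. Thus $\xi\in\partial D_x$, and $\xi/|\xi|$ is the outer unit normal to $S_R$ at $x$.

Comparing the volumes of cones over corresponding subsets of $S_R$ and $\partial K$ gives
\[
\frac{\langle x,\xi\rangle}{|\xi|}\,d\cH^{n-1}(x)=(1-\eps_R)^n\,d\mu(p).
\]
Differentiating $u(x_R(p))=R$ in $R$ gives $\langle x,\xi\rangle=(1-\eps_R)/|\partial_R\eps_R|$. Therefore
\[
\alpha(x,\xi)\,d\cH^{n-1}(x)=\frac{|\xi|\,\alpha(x,\xi)}{w(x)}\,J_R(p)\,d\mu(p).
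\]
We take $\chi_R'$ to be the first factor on the right and apply Lemma \ref{densitylemma} again.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{proofsec}

All three formulas of the theorem will be derived from the behavior of the functions
\[
W_\eps(p):=\eps^{\frac{n+1}2}\,w\big((1-\eps)p\big),\qquad p\in\partial K,\quad0<\eps\le1,
\]
as $\eps\searrow0$. In this section $c$ and $C$ denote positive constants which depend only on $n$ and may change from line to line.

\subsection{Step I: pointwise convergence}

\begin{proposition}\label{pointprop}
If $p\in\partial K$ is normal, then
\[
\lim_{\eps\searrow0}W_\eps(p)=W(p):=\frac{\sqrt{\kappa(p)}}{\big(2\langle p,\nu\rangle\big)^{\frac{n+1}2}}.
\]
If in addition $\kappa(p)>0$, then $\beta_K\big((1-\eps)p\big)\to1$.
\end{proposition}

Fix a normal point $p$ and write $h:=\langle p,\nu\rangle>0$. We magnify $K$ around $(1-\eps)p$ using the linear map
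\[
A_\eps:\nu^\perp\times\RR\to\RR^n,\qquad A_\eps(v,y):=\sqrt\eps\,v-\eps y\,p,
\]
which satisfies $|\det A_\eps|=\eps^{\frac{n+1}2}h$. Let
\[
P_\eps:=A_\eps^{-1}\big(K-(1-\eps)p\big)\qquad\text{and}\qquad P:=\left\{(v,y):1+y\ge\frac{\sff(v)}{2h}\right\}.
\]
Both sets contain the origin in their interiors.

\begin{lemma}\label{blowuplemma}
$P_\eps^\circ\to P^\circ$ in the Hausdorff metric as $\eps\searrow0$.
\end{lemma}

\begin{proof}
Fix $(v,y)$. This point belongs to $P_\eps$ if and only if $p+\sqrt\eps\,v-\eps(1+y)p\in K$. The displacement from $p$ has component $\eps(1+y)h$ in the direction $-\nu$, and component $\sqrt\eps\,v+O(\eps)$ in $\nu^\perp$. By \eqref{alexeq}, for small $\eps$ the condition reads
\[
\eps(1+y)h\ge\frac\eps2\,\sff(v)+o(\eps).
\]
So a point of $\inte P$ lies in $P_\eps$ for all small $\eps$, and a point outside $P$ lies outside $P_\eps$ for all small $\eps$. Applying this along rays from the origin, we find that $g_{P_\eps}\to g_P$ pointwise. These gauges are the support functions of $P_\eps^\circ$ and $P^\circ$, and pointwise convergence of support functions implies Hausdorff convergence.
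\end{proof}

\begin{lemma}\label{ellipsoidlemma}
The set $P^\circ$ is a possibly degenerate ellipsoid with semiaxes $\frac12$ and $\sqrt{\kappa_i/(2h)}$, $i=1,\dots,n-1$.
\end{lemma}

\begin{proof}
Use orthonormal coordinates on $\nu^\perp$ which diagonalize $\sff$. A point $(\eta,-s)$ belongs to $P^\circ$ if and only if $s\ge0$ and
\[
\sup_v\left(\langle\eta,v\rangle-\frac{s\,\sff(v)}{2h}\right)+s\le1.
\]
For $s=0$ this forces $\eta=0$. For $s>0$ it means that $\eta_i=0$ whenever $\kappa_i=0$, and that $\sum_{\kappa_i>0}h\eta_i^2/\kappa_i\le2s(1-s)$. The last inequality is equivalent to
\[
\sum_{\kappa_i>0}\frac{2h}{\kappa_i}\,\eta_i^2+4\left(s-\frac12\right)^2\le1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pointprop}]
We have $P_\eps^\circ=A_\eps^{\mathsf T}K^{(1-\eps)p}$, so that
\[
|P_\eps^\circ|=h\,\omega_nW_\eps(p)\qquad\text{and}\qquad\beta(P_\eps^\circ)=\beta_K\big((1-\eps)p\big).
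\]
Volume is continuous on compact convex sets, including degenerate ones. By the two lemmas,
\[
|P_\eps^\circ|\to|P^\circ|=\frac{\omega_n}2\,\frac{\sqrt{\kappa(p)}}{(2h)^{\frac{n-1}2}},
\]
which is the first assertion. If $\kappa(p)>0$, then $P^\circ$ is a nondegenerate ellipsoid, and $\beta(P^\circ_\eps)\to1$.
\end{proof}

\subsection{Step II: uniform bounds}

The following estimate takes the place of an integrable majorant.

\begin{proposition}\label{L2prop}
For every $0<\eps\le\frac14$,
\[
\int_{\partial K}W_\eps^2\,d\mu\le C\,|K^\circ|.
\]
\end{proposition}

We first prove a version which is integrated in the radial direction.

\begin{lemma}\label{MAlemma}
For every $0<\eps<1$,
\[
\int_{(1-\eps)K}|K^x|^2\,dx\le C\,\eps^{-n}\,|K^\circ|.
\]
\end{lemma}

\begin{proof}
For $x\in\inte K$, set
\[
F(x):=\int_{\RR^n}e^{\langle x,y\rangle-h_K(y)}\,dy=\int_{\RR^n}e^{-h_{K-x}(y)}\,dy.
\]
Since $|\{h_{K-x}\le t\}|=t^n|K^x|$, we have $F(x)=n!\,|K^x|$. Let $Y_x$ be a random vector with density $e^{-h_{K-x}}/F(x)$. The same identity gives
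\begin{equation}\label{meaneq}
\mathbb E\,h_{K-x}(Y_x)=n.
\end{equation}
The function $\Phi:=\log F$ is smooth on $\inte K$. Differentiation under the integral shows that $\nabla\Phi(x)$ is the mean $m$ of $Y_x$, and that $\nabla^2\Phi(x)$ is its covariance matrix $\Sigma$. In particular, $\Phi$ is strictly convex and $\nabla\Phi$ is injective.

\medskip
By Markov's inequality, $Y_x$ belongs with probability at least $\frac12$ to the ellipsoid
\[
\{y:\langle\Sigma^{-1}(y-m),y-m\rangle\le2n\},
\]
whose volume is $\omega_n(2n)^{n/2}\sqrt{\det\Sigma}$. The density of $Y_x$ is at most $1/F(x)$, because $h_{K-x}\ge0$. Hence
\begin{equation}\label{deteq}
\det\nabla^2\Phi(x)\ge c\,|K^x|^2.
\end{equation}

Now let $x\in(1-\eps)K$. Then $h_{K-x}\ge\eps h_K$, so by Jensen's inequality and \eqref{meaneq},
\[
h_K(\nabla\Phi(x))\le\mathbb E\,h_K(Y_x)\le\frac n\eps.
\]
Thus $\nabla\Phi$ maps $(1-\eps)K$ injectively into $(n/\eps)K^\circ$. By the change of variables formula,
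\[
\int_{(1-\eps)K}\det\nabla^2\Phi\,dx\le\left(\frac n\eps\right)^n|K^\circ|.
\]
Together with \eqref{deteq}, this proves the lemma.
\end{proof}

\begin{lemma}\label{monolemma}
For every $p\in\partial K$ and $0<\eps\le t\le1$,
\[
W_\eps(p)\le(t/\eps)^{\frac{n-1}2}\,W_t(p).
\]
\end{lemma}

\begin{proof}
The convex set $K-p$ contains the origin, so
\[
\frac\eps t\big(K-(1-t)p\big)=\frac\eps t(K-p)+\eps p\subseteq K-(1-\eps)p.
\]
Taking polars gives $K^{(1-\eps)p}\subseteq(t/\eps)K^{(1-t)p}$. Take volumes and multiply by $\eps^{\frac{n+1}2}/\omega_n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{L2prop}]
For $\eps\le t\le2\eps$ we have $1-t\ge\frac12$. By Lemma \ref{monolemma},
\[
W_\eps(p)^2\le C\,\eps^{n+1}\,|K^{(1-t)p}|^2\,(1-t)^{n-1}.
\]
Integrate over $t\in[\eps,2\eps]$ and $p\in\partial K$. By \eqref{polareq} and Lemma \ref{MAlemma},
\[
\eps\int_{\partial K}W_\eps^2\,d\mu\le C\,\eps^{n+1}\int_{(1-\eps)K}|K^x|^2\,dx\le C\,\eps\,|K^\circ|.\qedhere
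\]
\end{proof}

\subsection{Step III: integration}

We use Vitali's theorem in the following form: on a finite measure space, a sequence which is bounded in $L^2$ and converges almost everywhere also converges in $L^1$. Set
\[
j_R:=\frac{J_R}{\sinh^{n-1}R}\qquad\text{and}\qquad j:=2^n(1+b)^{-\frac{n-1}2}\,W.
\]
Since $2/(1+b)=2a/(1+a)$, we have $\int_{\partial K}j\,d\mu=\cA(K)$.

\begin{lemma}\label{limitlemma}
Let $\psi_R$ be uniformly bounded measurable functions on $\partial K$, and let $\psi\in\RR$. Suppose that $\psi_R(p)\to\psi$ as $R\to\infty$ for almost every normal point $p$ with $\kappa(p)>0$. Then
\[
\int_{\partial K}\psi_R\,j_R\,d\mu\to\psi\cdot\cA(K).
\]
\end{lemma}

\begin{proof}
By \eqref{epsReq} and \eqref{Jeq}, $j_R(p)=q_R(p)\,W_{\eps_R(p)}(p)$, where
\[
q_R:=\frac{2\,\eps_R^{-\frac{n-1}2}(1-\eps_R)^{n-1}}{\sinh^{n-1}R}\cdot\frac{e^{2R}}{e^{2R}+b}\longrightarrow2^n(1+b)^{-\frac{n-1}2}
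\]
uniformly on $\partial K$. Proposition \ref{pointprop} therefore gives $j_R\to j$ almost everywhere. Since $j=0$ where $\kappa=0$, it follows that $\psi_Rj_R\to\psi j$ almost everywhere.

Let $M:=1+\max_{\partial K}b$. Then $e^{-2R}\le\eps_R\le Me^{-2R}$. For large $R$, Lemma \ref{monolemma} gives
\[
W_{\eps_R(p)}(p)\le M^{\frac{n-1}2}\,W_{Me^{-2R}}(p).
\]
By Proposition \ref{L2prop}, the functions $\psi_Rj_R$ are bounded in $L^2(\mu)$ for large $R$. Vitali's theorem, applied along an arbitrary sequence $R\to\infty$, finishes the proof.
\end{proof}

We now prove \eqref{maineq}. The functions $\chi_R$ and $\chi_R'$ of Proposition \ref{integralprop} are bounded by $n^n$. By Proposition \ref{pointprop}, they tend to $1$ at almost every point with $\kappa>0$. Lemma \ref{limitlemma} yields
\[
\frac{\Area(S_R)}{\sinh^{n-1}R}=\int_{\partial K}\chi_R'\,j_R\,d\mu\to\cA(K)
\qquad\text{and}\qquad
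\int_{\partial K}\chi_R\,j_R\,d\mu\to\cA(K).
\]
Moreover,
\[
\Vol(B_R)=\int_0^R\sinh^{n-1}r\left(\int_{\partial K}\chi_r\,j_r\,d\mu\right)dr
\qquad\text{and}\qquad
\int_0^R\sinh^{n-1}r\,dr\sim\frac{\sinh^{n-1}R}{n-1}.
\]
This gives the formula for $\Vol(B_R)$.

\medskip
For \eqref{funkeq}, Propositions \ref{pointprop} and \ref{L2prop} and Vitali's theorem give $\int W_t\,d\mu\to\int W\,d\mu$ as $t\searrow0$. By \eqref{polareq},
\[
\int_{(1-\eps)K}w\,dx=\int_\eps^1t^{-\frac{n+1}2}(1-t)^{n-1}\left(\int_{\partial K}W_t\,d\mu\right)dt
=\eps^{-\frac{n-1}2}\left(\frac2{n-1}\int_{\partial K}W\,d\mu+o(1)\right).
\]
Inserting the definitions of $W$ and $\mu$ gives \eqref{funkeq}. This proves Theorem \ref{mainthm}.\hfill$\square$

\medskip
The same argument shows that points of distortion bounded away from $1$ do not contribute to the leading term.

\begin{proposition}\label{roundprop}
For every $\lambda>1$,
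\[
\Vol\big(B_R\cap\{\beta_K\ge\lambda\}\big)=o\big(e^{(n-1)R}\big)\qquad\text{as }R\to\infty.
\]
\end{proposition}

\begin{proof}
Let $Y:=\{\beta_K\ge\lambda\}$ and $\psi_R:=\mathbf 1_Y(x_R)\chi_R$. By Proposition \ref{pointprop}, $\psi_R(p)=0$ for all large $R$ whenever $p$ is normal and $\kappa(p)>0$. Apply Lemma \ref{limitlemma} with $\psi=0$, and integrate in $R$ using Proposition \ref{integralprop}.
\end{proof}

\section{Proof of Theorem \ref{gapthm}}\label{gapsec}

Fix $n$ and $\lambda>1$. We write $B_K(x,R)$ and $S_K(x,R)$ for the closed Hilbert ball and the Hilbert sphere about $x$. Let $N_K(x,R)$ be the largest cardinality of a separated subset of
\[
S_K(x,R)\cap\{\beta_K\ge\lambda\}.
\]
This number is projectively invariant, and it is finite by Lemma \ref{balllemma}.

\begin{lemma}\label{littleolemma}
For fixed $K$ and $x$, we have $N_K(x,R)=o(e^{(n-1)R})$ as $R\to\infty$.
\end{lemma}

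\begin{proof}
By Lemma \ref{liplemma}, there is $\eta=\eta(n,\lambda)\in(0,\frac12)$ such that $\beta_K\ge\sqrt\lambda$ on $B_K(z,\eta)$ whenever $\beta_K(z)\ge\lambda$. Consider a separated set as in the definition of $N_K(x,R)$. The balls of radius $\eta$ about its points are disjoint and lie in
\[
B_K(x,R+1)\cap\{\beta_K\ge\sqrt\lambda\}.
\]
By Lemma \ref{balllemma}, their volumes are bounded below by a positive constant depending only on $n$ and $\eta$. Now apply Proposition \ref{roundprop} to $K-x$, with $\sqrt\lambda$ in place of $\lambda$.
\end{proof}

The rate of convergence in Lemma \ref{littleolemma} depends on $K$ and $x$. Compactness nevertheless gives a definite gain at some radius of bounded size.

\begin{lemma}\label{scalelemma}
There is an integer $R_1=R_1(n,\lambda)\ge2$ such that, for every convex body $K\subseteq\RR^n$ and every $x\in\inte K$, some integer $R\in[2,R_1]$ satisfies
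\[
N_K(x,R)\le\tfrac14\,e^{(n-1)(R-1)}.
\]
\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{projlemma}, there are normalized bodies $K_i$ such that
\[
N_{K_i}(0,R)>\tfrac14\,e^{(n-1)(R-1)}\qquad\text{for all integers }2\le R\le i.
\]
By Blaschke's selection theorem, a subsequence converges to a normalized body $K$.

Fix an integer $R\ge2$, and let $m$ be the least integer exceeding $\frac14e^{(n-1)(R-1)}$. For $i\ge R$, choose a separated set
\[
\{z_i^1,\dots,z_i^m\}\subseteq S_{K_i}(0,R)\cap\{\beta_{K_i}\ge\lambda\}.
\]
By \eqref{disteq}, these points belong to $(1-e^{-2R})K_i$. Along a further subsequence they converge to points $z^1,\dots,z^m$ of $(1-e^{-2R})K\subseteq\inte K$. The distance and the distortion are jointly continuous in the body and in its interior points. Hence the limit points form a separated subset of $S_K(0,R)\cap\{\beta_K\ge\lambda\}$, and $N_K(0,R)\ge m$. Since $R$ was arbitrary, this contradicts Lemma \ref{littleolemma}.
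\end{proof}

\begin{proof}[Proof of Theorem \ref{gapthm}]
Set
\[
\delta:=\frac{\log2}{R_1}\qquad\text{and}\qquad\theta:=n-1-\delta>0.
\]
By Lemma \ref{scalelemma}, each $o\in Z$ has a radius $R=R(o)\in[2,R_1]$ such that
\begin{equation}\label{gaineq}
N_K(o,R)\le\tfrac12\,e^{\theta(R-1)}.
\end{equation}
Let $Q(r)$ be the supremum, over $o\in Z$, of the cardinalities of separated subsets of $Z\cap B_K(o,r)$. By Lemma \ref{balllemma}, $Q(R_1)\le C_1$ for a constant $C_1=C_1(n,\lambda)$. We claim that
\begin{equation}\label{claimeq}
Q(r)\le2C_1e^{\theta r}\qquad\text{for all }r\ge0.
\end{equation}
This holds for $r\le R_1$. Let $r>R_1$, and assume that it holds for all radii up to $r-1$.

\medskip
Fix $o\in Z$ and put $R=R(o)$. Choose a maximal separated subset $\{z_1,\dots,z_N\}$ of $Z\cap S_K(o,R)$. Since $\beta_K\ge\lambda$ on $Z$, we have $N\le N_K(o,R)$.

Suppose that $z\in Z$ and $R\le d_K(o,z)\le r$. The segment $[o,z]$ is a geodesic contained in $Z$. It meets $Z\cap S_K(o,R)$ at a point $y$ with $d_K(y,z)\le r-R$. By maximality, $d_K(y,z_i)<1$ for some $i$. Thus
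\[
Z\cap B_K(o,r)\subseteq B_K(o,R)\cup\bigcup_{i=1}^NB_K(z_i,r-R+1).
\]
All the centers belong to $Z$, and $r-R+1\le r-1$. By \eqref{gaineq} and the induction hypothesis, a separated subset of $Z\cap B_K(o,r)$ has at most
\[
C_1+\tfrac12\,e^{\theta(R-1)}\cdot2C_1e^{\theta(r-R+1)}=C_1+C_1e^{\theta r}\le2C_1e^{\theta r}
\]
points. This proves \eqref{claimeq}, and with it the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Take $Z=\inte K$. The unit balls about the points of a maximal separated subset of $B_R$ cover $B_R$. Their volumes are bounded in terms of $n$ by Lemma \ref{balllemma}, so $\Ent(K)\le n-1-\delta$. Consequently, $\Ent(K)=n-1$ implies $\inf\beta_K=1$. Lemma \ref{projlemma} then provides projective images of $K$ converging to $\BB$.

\medskip
(ii) By Lemma \ref{projlemma}, the continuous function $\beta_K$ is $\Gamma$-invariant and everywhere greater than $1$. By cocompactness, $\lambda:=\inf_Z\beta_K>1$. The group $\Gamma$ is discrete and acts isometrically on a proper metric space, so the number $m$ of elements $\gamma$ with $d_K(o,\gamma o)\le1$ is finite. Choose a maximal separated subset of $\Gamma o\cap B_K(o,R)$. By Theorem \ref{gapthm},
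\[
\#\{\gamma\in\Gamma:d_K(o,\gamma o)\le R\}\le m\,Ce^{(n-1-\delta)R}.\qedhere
\]
\end{proof}

\appendix
\section{Appendix}

\subsection{Hilbert balls of fixed radius}

\begin{lemma}\label{balllemma}
For every $r>0$ there are constants $c(n,r),C(n,r)>0$ such that
\[
c(n,r)\le\Vol(B_K(x,r))\le C(n,r)
\]
for every convex body $K\subseteq\RR^n$ and every $x\in\inte K$. The cardinality of a separated subset of $B_K(x,r)$ is bounded in terms of $n$ and $r$.
\end{lemma}

\begin{proof}
We may assume that $K$ is normalized and $x=0$. Then $|z|\le g_K(z)\le n|z|$, and \eqref{disteq} gives
\begin{equation}\label{balleq}
\frac{\tanh r}n\,\BB\subseteq B_K(0,r)\subseteq(1-e^{-2r})K.
\end{equation}
For $z$ in the set on the right, $n^{-1}e^{-2r}\BB\subseteq K-z\subseteq2\BB$. Hence $2^{-n}\le w(z)\le(ne^{2r})^n$, and the volume bounds follow from Lemma \ref{densitylemma}. For the last assertion, the balls of radius $\frac13$ about the points of a separated subset of $B_K(x,r)$ are disjoint and lie in $B_K(x,r+1)$.
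\end{proof}

\subsection{Variation of the distortion}

\begin{lemma}\label{liplemma}
If $t:=2n\,d_K(x,z)<1$, then
\[
\beta_K(x)\le\frac{1+3t}{1-t}\,\beta_K(z).
\]
\end{lemma}

\begin{proof}
Assume again that $K$ is normalized and $x=0$. By \eqref{balleq}, $|z|\le2d_K(0,z)$, so $\pm z\in tK$. Therefore $(1-t)K\subseteq K-z\subseteq(1+t)K$, and by polarity,
\[
(1-t)K^z\subseteq K^\circ\subseteq(1+t)K^z.
\]
Let $\lambda=\beta_K(z)$ and $c+E\subseteq K^z\subseteq c+\lambda E$. Since $0\in K^z$, we have $c\in\lambda E$. It follows that
\[
(1-t)c+(1-t)E\subseteq K^\circ\subseteq(1+t)c+(1+t)\lambda E\subseteq(1-t)c+(1+3t)\lambda E.\qedhere
\]
\end{proof}

\end{document}
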